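# Born–Oppenheimer approximation for extended systems: Error bounds uniform in the number of nuclei

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the time-dependent Born–Oppenheimer approximation for interacting lattice electrons coupled to quantum nuclei, with error bounds for local observables that are independent of the size of the system. The electronic Hamiltonian has finite range, and its ground state must be gapped only near the classical motion of the nuclei. The kinetic energy may be extensive. For every $n$ we construct dressed Born–Oppenheimer states and a quasi-local effective nuclear Hamiltonian that reproduce the full dynamics up to $\mathcal O(\varepsilon^n)$, where $\varepsilon^2$ is the mass ratio. We identify this Hamiltonian to second order, and we derive classical molecular dynamics and the harmonic evolution of fluctuations uniformly in the volume. For saturating couplings, the reduction holds for all nuclear states with bounded moments of the individual momenta. The proof extends the quasi-local dressing of many-body adiabatic theory from one external parameter to an extensive number of quantised ones.

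## 1 Introduction

The subject of this paper is the Schrödinger equation
$$
\mathrm i\varepsilon\,\partial_t\Psi=H^\varepsilon(t)\Psi,\qquad H^\varepsilon(t)=\sum_{x\in\Lambda}\frac{p_x^2}{2}+H_{\rm e}(t,q),\qquad p_x=-\mathrm i\varepsilon\,\partial_{q_x},\tag{1.1}
$$
for a solid occupying a finite part $\Lambda$ of a $d$-dimensional lattice. Here $q\in\mathbb R^\Lambda$ collects the nuclear displacements. The operator $H_{\rm e}(t,q)$ is a finite-range Hamiltonian for interacting lattice electrons and includes the potential energy of the nuclei. Its lowest eigenvalue $E(t,q)$ is assumed to be simple and uniformly gapped for $q$ in a box. The explicit time dependence is optional. We are interested in small but fixed $\varepsilon$ and arbitrarily large $|\Lambda|$.

Our main result is a space-adiabatic theorem for this regime. For each $n$ there are an isometry $J(t)$ from the nuclear Hilbert space into the full one and an effective nuclear Hamiltonian $H_{\rm eff}(t)$ with the following property. If $\psi(t)$ is a wave packet evolving under $H_{\rm eff}$ and $\Psi(0)=J(0)\psi(0)$, then
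$$
\sup_\Lambda\big|\langle\Psi(t),A\Psi(t)\rangle-\langle J(t)\psi(t),A\,J(t)\psi(t)\rangle\big|=\mathcal O(\varepsilon^n)\tag{1.2}
$$
for all local observables $A$ and times of order one. On this time scale every nucleus may move a distance of order one. At leading order, the nuclei obey $\ddot Q=-\nabla E(t,Q)$ and the electrons are locally in the ground state belonging to $Q(t)$.

The restriction to local observables is necessary. For $|\Lambda|$ identical uncoupled molecules, the overlap of the true and the approximate state is the $|\Lambda|$-th power of the overlap for one molecule. It therefore tends to zero unless the approximation is exact.

The Born–Oppenheimer approximation [BO] underlies the theory of lattice vibrations [BH], but its mathematical theory has been developed for molecules. Wave packet expansions go back to Hagedorn [Ha] and were made exponentially accurate in [HJ]. The decoupling of an electronic band was proved in [ST] and extended to all orders in [MS, NS, PST1, PST2]. These are norm estimates for a fixed number of nuclei, so they cannot be uniform in the volume.

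Volume-independent bounds are known for the *time*-adiabatic problem, where the slow variable is a prescribed function of time. They are due to Bachmann, De Roeck and Fraas [BDF], were extended in [MT, Te], and were carried over to infinite systems by Henheik and Teufel [HT]. To our knowledge, no such bound was known when the slow variables are themselves an extended quantum system.

We take from [BDF, Te, HT] the idea of dressing the ground state, order by order, with a unitary whose generator is a sum of local terms built from the quasi-local inverse of the Liouvillian [HW, BMNS]. Two new difficulties arise.

1. The generator now depends on the non-commuting variables $q$ and $p$, and its tails involve arbitrarily many of them. The usual Calderón–Vaillancourt bounds deteriorate too quickly with the number of variables; see [AJN] for bounds under conditions on derivatives of unbounded total order. We use operators with absolutely summable Fourier series in $p$ and smooth coefficients in $q$. Norms of Wiener type are classical [Sj]. What matters here is that the inverse Liouvillian acts on the coefficients only.

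2. A large sample almost certainly contains some nuclei that are very fast or far from their classical position. The wave function is then essentially supported where no gap is assumed. We deal with this by cutting off each degree of freedom separately and removing the cutoffs inside the light cone of the observable. This step uses a volume-independent version of Hepp's fluctuation estimates [He].

We do not treat continuum electrons, Coulomb tails or degenerate bands. As in the time-adiabatic results, the initial state has to be dressed, and we make no claim about undressed Born–Oppenheimer states. If the coupling is switched on smoothly, however, the dressed initial state is simply a product state.

Section 2 introduces the relevant classes of operators and states. The results are stated in Section 3 and proved in Section 4. Appendix A recalls the Lieb–Robinson estimates we use, Appendix B shows that our operations preserve locality, and Appendix C controls the nuclear fluctuations.

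## 2 Mathematical framework

### 2.1 The lattice and local observables

Let $\Lambda$ be a finite metric space whose closed balls satisfy $|B_r(x)|\le c_0(1+r)^d$. Boxes and tori in $\mathbb Z^d$ are examples. Several nuclear coordinates per cell are accommodated by using several sites per cell. For $X\subset\Lambda$ put $X_r=\bigcup_{x\in X}B_r(x)$.

Let $\mathfrak F$ be the fermionic Fock space over $\ell^2(\Lambda,\mathbb C^s)$, and let $\mathcal A_X$ be the even part of the CAR algebra of $X$. We set
$$
\mathcal H_{\rm nuc}=L^2(\mathbb R^\Lambda),\qquad \mathcal H=\mathcal H_{\rm nuc}\otimes\mathfrak F,\qquad \mathcal B_X=B(L^2(\mathbb R^X))\otimes\mathcal A_X .
$$
The algebras $\mathcal B_X$ and $\mathcal B_Y$ commute if $X\cap Y=\emptyset$. Time ranges over $I=[0,T]$, and $\partial_x$ stands for $\partial_{q_x}$.

All objects are families indexed by $\Lambda$ and $\varepsilon\in(0,1]$. **Constants never depend on $\Lambda$, $\varepsilon$, $t$ or lattice sites.** They may depend on $T$, on the order of the approximation, on fixed cutoff functions and on the constants in the hypotheses.

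### 2.2 Sums of local terms

An operator $O$ is *localised at $x$* if $\|O\|\le C$ and $\operatorname{dist}(O,\mathcal B_{B_r(x)})\le C_m(1+r)^{-m}$ for all $r,m$. We write $\mathcal L^{\rm op}$ for the class of sums $\sum_xO_x$ with $O_x$ localised at $x$.

A *coefficient supported in $X$* is a smooth function $f:I\times\mathbb R^\Lambda\to\mathcal A_X$ that depends on $q$ only through $(q_y)_{y\in X}$. It acts on $\mathcal H$ by multiplication. Let $\|f\|_k$ be the largest supremum norm of a partial derivative of $f$ of total order at most $k$.

**Definition 2.1** (Semiclassical operators). The class $\mathcal S_x$ consists of the operators
$$
O=\sum_{r\in\mathbb N_0}\sum_\xi f^r_\xi(t,q)\,\mathrm e^{\mathrm i\xi\cdot p}\qquad\text{with}\qquad \sum_{r,\xi}(1+r+|\xi|_1)^m\,\|f^r_\xi\|_m\le C_m\quad\text{for all }m.\tag{2.1}
$$
Here $f^r_\xi$ is supported in $B_r(x)$, and $\xi$ runs over a countable subset of $\mathbb R^{B_r(x)}$. We call the weighted sums in (2.1) the *seminorms* of the representation. If only $\xi=0$ occurs, $O$ is a *coefficient localised at $x$*.

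The class $\mathcal L\subset\mathcal L^{\rm op}$ consists of the sums $\sum_xO_x$ with $O_x\in\mathcal S_x$. An element is *scalar* if all its coefficients are multiples of the identity. Scalar elements also act on $\mathcal H_{\rm nuc}$.

Coefficients may depend on $\varepsilon$, and $B\in\varepsilon^j\mathcal L$ means $\varepsilon^{-j}B\in\mathcal L$. A coefficient $f$ localised at some site satisfies
$$
\sum_y\|\partial_yf\|_0+\sum_{y,y'}\|\partial_y\partial_{y'}f\|_0\le C.\tag{2.2}
$$

### 2.3 States

For $z=(Q,P)\in\mathbb R^\Lambda\times\mathbb R^\Lambda$ define the fluctuation operators
$$
\tilde q_x=\varepsilon^{-1/2}(q_x-Q_x),\qquad \tilde p_x=\varepsilon^{-1/2}(p_x-P_x).
$$
For a vector $\varphi$, let $M_k(\varphi,z)$ be the maximum of $\|Z_1\cdots Z_j\varphi\|$ over $0\le j\le k$ and over all choices of fluctuation operators $Z_i$.

A unit vector $\varphi$ is *concentrated at $z$* if $M_k(\varphi,z)\le C_k$ for all $k$. It is *centred* if, in addition, all fluctuation operators have expectation zero.

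Everything below also holds for density matrices $\rho$, with $\varphi=\rho^{1/2}$ and the Hilbert–Schmidt norm. Gaussian states with variances $\mathcal O(\varepsilon)$ are concentrated. Examples are coherent states and displaced thermal states of a pinned harmonic crystal at temperature $\mathcal O(\varepsilon)$.

## 3 Main results

### 3.1 Assumptions

> **(A1) Locality.** $H_{\rm e}=\sum_xh_x$, where $h_x$ is a self-adjoint coefficient supported in $B_{r_0}(x)$, and $\|h_x\|_k\le C_k$ for all $k$.
>
> **(A2) Gap.** There are $a\ge0$, $\delta,g>0$ and a smooth curve $c:I\to\mathbb R^\Lambda$ with $|\partial_t^kc|_\infty\le C_k$ for $k\ge1$, such that the following holds. Whenever $|q-c(t)|_\infty\le a+2\delta$, the lowest eigenvalue $E(t,q)$ of $H_{\rm e}(t,q)$ is simple and has distance at least $g$ from the rest of the spectrum.

For example, a band insulator with displacement-dependent hopping satisfies (A2) on a small box around $c=0$, because its one-particle Hamiltonian changes by $\mathcal O(|q|_\infty)$ in norm. The gap persists under weak interactions [DS].

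Fix $b>0$. A solution $z(t)=(Q(t),P(t))$ of
$$
\dot Q_x=P_x,\qquad \dot P_x=-\partial_xE(t,Q)\tag{3.1}
$$
is called *admissible* if $|Q(t)-c(t)|_\infty\le a$ and $|P(t)|_\infty\le b$ on $I$. The case $a=0$, $c=Q$ corresponds to a gap near a single trajectory.

We next introduce cutoffs. Let $\chi$ be a real smooth function with bounded derivatives and $|\chi|\le a+2\delta$. Let $\kappa$ be a real smooth periodic function. Put
$$
q^\sharp_x=c_x(t)+\chi(q_x-c_x(t)),\qquad H_\kappa=\sum_x\kappa(p_x),\qquad H^\sharp=H_\kappa+H^\sharp_{\rm e}.
$$
Here $H^\sharp_{\rm e}$, $h_x^\sharp$ and $E^\sharp$ are obtained from $H_{\rm e}$, $h_x$ and $E$ by substituting $q^\sharp$ for $q$. Thus $H_{\rm e}^\sharp$ is gapped for every $q$. Except in Theorems 3.4 and 3.5, we fix the cutoffs so that
$$
\chi(s)=s\quad\text{for }|s|\le a+\delta,\qquad \kappa(s)=s^2/2\quad\text{for }|s|\le b+1.\tag{3.2}
$$

### 3.2 Born–Oppenheimer approximation and classical limit

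The first theorem concerns the dynamics (1.1) without any cutoff. The cutoffs only enter the construction of the approximation.

**Theorem 3.1** (Born–Oppenheimer approximation to all orders). *Assume (A1) and (A2), and let $n\in\mathbb N$. There are isometries $J(t):\mathcal H_{\rm nuc}\to\mathcal H$ and a self-adjoint scalar $H_{\rm eff}\in\mathcal L$ with the following properties.*

1. ***Effective dynamics.** Let $z$ be admissible and let $\psi$ be concentrated at $z(0)$. Let $\Psi(t)$ solve (1.1) with $\Psi(0)=J(0)\psi$, and let $\psi(t)$ solve $\mathrm i\varepsilon\dot\psi=H_{\rm eff}\psi$ with $\psi(0)=\psi$. Then, for all $t\in I$, $X\subset\Lambda$ and $A\in\mathcal B_X$,*
$$
\big|\langle\Psi(t),A\Psi(t)\rangle-\langle\psi(t),J(t)^*AJ(t)\psi(t)\rangle\big|\le C\,\varepsilon^n\,|X|^2\,\|A\|.\tag{3.3}
$$

2. ***Leading order.** There is a smooth normalised ground state $\Omega(t,q)$ of $H^\sharp_{\rm e}(t,q)$ such that, with $(J_0\psi)(q)=\psi(q)\Omega(t,q)$ and for all $A\in\mathcal B_X$,*
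$$
\|J^*AJ-J_0^*AJ_0\|\le C\varepsilon|X|\|A\|,\qquad H_{\rm eff}-H_\kappa-E^\sharp\in\varepsilon\mathcal L.
$$

3. ***Autonomous systems.** If the $h_x$ and $c$ do not depend on $t$, then neither do $J$ and $H_{\rm eff}$.*

4. ***Switching.** Suppose that, for $t$ in some interval $[0,t_1]$ with $t_1>0$, each $h_x$ is a constant operator plus a scalar function. Then $J(0)\psi=\psi\otimes\Omega_0$, where $\Omega_0$ is the initial electronic ground state.*

To describe $H_{\rm eff}$, let the indices $\mu,\nu$ run over $\Lambda\cup\{\circ\}$. Put $\partial_\circ=\partial_t$, $v_\circ=1$ and $v_x=\kappa'(p_x)$. Let $\Pi$ be the projection onto $\Omega$.

**Proposition 3.2** (Expansion of the effective Hamiltonian). *Modulo $\varepsilon^3\mathcal L$,*
$$
H_{\rm eff}=J_0^*H^\sharp J_0-\mathrm i\varepsilon J_0^*\dot J_0-\varepsilon^2\sum_{\mu,\nu}\mathcal M_{\mu\nu}\,v_\mu v_\nu,
$$
*where $\mathcal M_{\mu\nu}=\operatorname{Re}\big\langle\partial_\mu\Omega,(H^\sharp_{\rm e}-E^\sharp)^{-1}(1-\Pi)\partial_\nu\Omega\big\rangle$.*

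The compression $J_0^*H^\sharp J_0$ contains the Berry connection and the Born–Huang potential, and $\mathcal M$ is the mass correction. For molecules this formula is known [PST2]. The new point is that the error is $\mathcal O(\varepsilon^3)$ per site.

**Corollary 3.3** (Molecular dynamics and phonons). *In the situation of Theorem 3.1(1), let $\omega_t$ be the expectation in the ground state of $H_{\rm e}(t,Q(t))$.*

*(a) Let $\psi$ be centred, let $F(q)$ be a coefficient supported in $X$ with all $\|F\|_k$ finite, and let $\xi\in\mathbb R^X$. Then*
$$
\big|\langle\Psi(t),F(q)\mathrm e^{\mathrm i\xi\cdot p}\Psi(t)\rangle-\omega_t\big(F(Q(t))\big)\,\mathrm e^{\mathrm i\xi\cdot P(t)}\big|\le C\varepsilon .
$$

*(b) Let the operators $q_x^{\rm lin}(t)$ solve*
$$
\ddot q^{\rm lin}_x=-\sum_y\partial_x\partial_yE(t,Q(t))\,q_y^{\rm lin},\qquad q^{\rm lin}_x(0)=\tilde q_x,\quad\dot q^{\rm lin}_x(0)=\tilde p_x,\tag{3.4}
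$$
*with fluctuation operators taken at $z(0)$. Then, for $\theta\in\mathbb R^X$,*
$$
\big|\langle\Psi(t),\mathrm e^{\mathrm i\theta\cdot(q-Q(t))/\sqrt\varepsilon}\,\Psi(t)\rangle-\langle\psi,\mathrm e^{\mathrm i\theta\cdot q^{\rm lin}(t)}\psi\rangle\big|\le C\sqrt\varepsilon .
$$

*The constants may depend on $\operatorname{diam}X$ and on the norms of $F$, $\xi$ and $\theta$.*

Concentration is needed only to keep the nuclei in the gapped region. It can be dropped if the coupling saturates, that is, if $H^\sharp_{\rm e}$ itself is the electronic Hamiltonian. This admits, in particular, Maxwellian momenta at a temperature of order one.

**Theorem 3.4** (Arbitrary nuclear states). *Assume (A1) and (A2). Let $\chi$ be any cutoff as in Section 3.1, not necessarily satisfying (3.2), and replace $H_{\rm e}$ by $H_{\rm e}^\sharp$ in (1.1). For $n\in\mathbb N$ and $\beta\in(0,1)$ there are $J$ and $H_{\rm eff}$ such that (3.3) holds for every unit vector $\psi$ with*
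$$
\max_x\|p_x^k\psi\|\le C_k\quad\text{for all }k.
$$
*Properties 2–4 and Proposition 3.2 hold with the error bounds multiplied by $\varepsilon^{-\beta}$. Here $\kappa(s)=s^2/2$ for $|s|\le\varepsilon^{-\alpha}$, with some $\alpha=\alpha(n,\beta,d)>0$.*

### 3.3 General space-adiabatic theorem

Both theorems follow from an operator statement about $H^\sharp$. In it, we keep track of the size of $\kappa(s)=\sum_\xi\hat\kappa_\xi\mathrm e^{\mathrm i\xi s}$ by a parameter $\lambda\ge1$, on which constants do not depend:
$$
\sum_\xi(1+|\xi|)^m|\hat\kappa_\xi|\le C_m\lambda\quad\text{for all }m.\tag{3.5}
$$

**Theorem 3.5** (General space-adiabatic theorem). *Assume (A1), (A2) and (3.5), and let $N\ge3$. There is $M=M(N)\geq1$ such that the following holds whenever $\varepsilon\lambda^M\le1$. There are isometries $J(t)$, a self-adjoint scalar $H_{\rm eff}\in\lambda^M\mathcal L$ and a self-adjoint, norm-continuous $R(t)\in\lambda^M\mathcal L^{\rm op}$ with*
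$$
\mathrm i\varepsilon\dot J=(H^\sharp-\varepsilon^NR)J-JH_{\rm eff}.\tag{3.6}
$$
*Properties 2–4 of Theorem 3.1 hold with the error bounds multiplied by $\lambda^M$. The propagators $\mathsf U^\sharp(t)$ and $\mathsf U_{\rm eff}(t)$ from time $0$ satisfy, for $A\in\mathcal B_X$,*
$$
\big\|J(0)^*\mathsf U^\sharp(t)^*A\,\mathsf U^\sharp(t)J(0)-\mathsf U_{\rm eff}(t)^*J(t)^*AJ(t)\mathsf U_{\rm eff}(t)\big\|\le C\lambda^M\varepsilon^{N-d-1}|X|^2\|A\|.\tag{3.7}
$$

## 4 Proofs of the main results

We first recall the inverse Liouvillian [HW, BMNS]. Choose an even real Schwartz function $w$ such that $\hat w(\omega)=\int w(s)\mathrm e^{\mathrm i\omega s}\mathrm ds$ is supported in $(-g,g)$ and $\hat w(0)=1$. Let $W(s)=\operatorname{sgn}(s)\int_{|s|}^\infty w$. Then $W$ is odd, decays rapidly, and has transform $\hat W(\omega)=\mathrm i(1-\hat w(\omega))/\omega$. For a self-adjoint $H$ on $\mathfrak F$ set
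$$
\mathcal I_Hf=\int W(s)\,\mathrm e^{\mathrm isH}f\mathrm e^{-\mathrm isH}\,\mathrm ds,\qquad \mathcal D_Hf=\int w(s)\,\mathrm e^{\mathrm isH}f\mathrm e^{-\mathrm isH}\,\mathrm ds .
$$
Suppose that $H$ has a simple lowest eigenvalue $E$ with projection $\Pi$ and gap at least $g$. Taking matrix elements in an eigenbasis gives
$$
\begin{gathered}
f+\mathrm i[H,\mathcal I_Hf]=\mathcal D_Hf,\qquad[\mathcal D_Hf,\Pi]=0,\\
\Pi(\mathcal I_Hf)\Pi=0,\qquad(\mathcal I_Hf)\Pi=\mathrm i(H-E)^{-1}(1-\Pi)f\,\Pi .
\end{gathered}\tag{4.1}
$$

### Proof of Theorem 3.5

We give the construction for $\lambda=1$ and restore $\lambda$ in step (d).

**(a) Trivialising the band.** For $u\in[0,1]$ let
$$
H_u(t,q)=H_{\rm e}\big(ut,\;c(ut)+u\,\chi(q-c(t))\big),
$$
where $\chi$ acts on each coordinate. This path joins the constant operator $H_{\rm e}(0,c(0))$, with normalised ground state $\Omega_0$, to $H_{\rm e}^\sharp(t,q)$. It is gapped by (A2), and both $H_u$ and $\partial_uH_u$ satisfy (A1). Define
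$$
K_u=\mathcal I_{H_u}(\partial_uH_u),\qquad\partial_uU_u=\mathrm iK_uU_u,\qquad U_0=1,\qquad U=U_1 .
$$
By (4.1) and first-order perturbation theory, the ground state projections obey $\partial_u\Pi_u=\mathrm i[K_u,\Pi_u]$. Hence $\Omega=U\Omega_0$ is a ground state of $H_{\rm e}^\sharp$. Equivalently,
$$
G=U^*H^\sharp_{\rm e}U
$$
has the ground state $\Omega_0$ for all $(t,q)$. Write $\iota\psi=\psi\otimes\Omega_0$ and $\Pi_0=\iota\iota^*$, so that $J_0=U\iota$.

By Lemma B.2, $K_u$, $G$ and $E^\sharp=\iota^*G\iota$ are sums of localised coefficients. Differentiating the equation for $U_u$ gives
$$
A_\mu:=-\mathrm iU^*\partial_\mu U=\int_0^1U_u^*(\partial_\mu K_u)U_u\,\mathrm du .
$$
By Lemmas B.1 and B.2, $A_x$ is a self-adjoint coefficient localised at $x$, and $A_\circ\in\mathcal L$. Since $\partial_xU=\mathrm iUA_x$, every $q$-derivative of $U$ is bounded by a constant depending only on its order.

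We now conjugate the kinetic energy. Let $Y_x(\sigma)=U(t,q)^*U(t,q+\sigma e_x)$. Then
$$
U^*\kappa(p_x)U-\kappa(p_x)=\sum_\xi\hat\kappa_\xi\,\big(Y_x(\varepsilon\xi)-1\big)\,\mathrm e^{\mathrm i\xi p_x}.
$$
Since $\partial_\sigma Y_x=\mathrm iY_x\,A_x(t,q+\sigma e_x)$, we have
$$
Y_x(\varepsilon\xi)-1=\mathrm i\varepsilon\xi\int_0^1Y_x(u\varepsilon\xi)\,A_x(t,q+u\varepsilon\xi e_x)\,\mathrm du .
$$
By Lemma B.2(iii), the integrand is localised at $x$, with seminorms growing polynomially in $|\xi|$. By the same identity and (B.2), it differs from $A_x$ by $\varepsilon$ times another such coefficient. Summing with (3.5), we obtain
$$
\tilde H:=U^*H^\sharp U-\mathrm i\varepsilon U^*\dot U=H_\kappa+G+\varepsilon V,\qquad V\in\sum_\mu A_\mu v_\mu+\varepsilon\mathcal L\subset\mathcal L.\tag{4.2}
$$

**(b) The homological equation.** We claim that for every self-adjoint $B\in\mathcal L$ there are self-adjoint $S',D'\in\mathcal L$ with
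$$
B+\mathrm i[H_\kappa+G,S']-D'\in\varepsilon\mathcal L,\qquad[D',\Pi_0]=0,\qquad\iota^*S'\iota=0.\tag{4.3}
$$
Write $B=\sum f\mathrm e^{\mathrm i\xi\cdot p}$, suppressing the indices, and set
$$
S''=\sum(\mathcal I_Gf)\,\mathrm e^{\mathrm i\xi\cdot p},\qquad D''=\sum(\mathcal D_Gf)\,\mathrm e^{\mathrm i\xi\cdot p}.
$$
We have $\mathcal I_Gf=U^*\mathcal I_{H^\sharp_{\rm e}}(UfU^*)U$, and likewise for $\mathcal D_G$. The seminorm bounds of Lemma B.2 therefore give $S'',D''\in\mathcal L$.

By Lemma B.1(ii), $[H_\kappa,S'']\in\varepsilon\mathcal L$, and $[G,S'']$ equals $\sum[G,\mathcal I_Gf]\mathrm e^{\mathrm i\xi\cdot p}$ modulo $\varepsilon\mathcal L$. As $\Pi_0$ commutes with $\mathrm e^{\mathrm i\xi\cdot p}$, (4.1) shows that $S''$ and $D''$ satisfy (4.3). Their adjoints do so as well, and we take $S'$ and $D'$ to be their self-adjoint parts.

**(c) Dressing.** For self-adjoint $S\in\mathcal L$ put $C_S=\mathrm i[\tilde H,S]+\varepsilon\dot S\in\mathcal L$. In the frame $\mathcal U=U\mathrm e^{\mathrm i\varepsilon S}$ the Hamiltonian is
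$$
\hat H:=\mathcal U^*H^\sharp\mathcal U-\mathrm i\varepsilon\,\mathcal U^*\dot{\mathcal U}=\tilde H+\varepsilon\int_0^1\mathrm e^{-\mathrm iu\varepsilon S}C_S\,\mathrm e^{\mathrm iu\varepsilon S}\,\mathrm du .
$$
Taylor's formula gives $\hat H=\mathcal T(S)+\varepsilon^NR_1$, where
$$
\mathcal T(S)=\tilde H+\varepsilon\sum_{k=0}^{N-2}\frac{(-\mathrm i\varepsilon\operatorname{ad}_S)^k\,C_S}{(k+1)!}.\tag{4.4}
$$
The remainder $R_1$ is an integral over $u\in[0,1]$, with bounded weight, of $\mathrm e^{-\mathrm iu\varepsilon S}(\operatorname{ad}_S^{N-1}C_S)\mathrm e^{\mathrm iu\varepsilon S}$. By Lemmas B.1(i) and A.2(ii), $R_1\in\mathcal L^{\rm op}$.

We show by induction on $j=1,\dots,N$ that there are self-adjoint $S,D,B\in\mathcal L$ with
$$
\mathcal T(S)=H_\kappa+G+\varepsilon D+\varepsilon^jB,\qquad[D,\Pi_0]=0,\qquad\iota^*S\iota=0.\tag{4.5}
$$
For $j=1$ take $S=D=0$ and $B=V$. Given (4.5), choose $S'$ and $D'$ as in (4.3). By (4.4) and Lemma B.1(i),
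$$
\mathcal T(S+\varepsilon^{j-1}S')-\mathcal T(S)\in\mathrm i\varepsilon^j[H_\kappa+G,S']+\varepsilon^{j+1}\mathcal L .
$$
Thus $S+\varepsilon^{j-1}S'$ and $D+\varepsilon^{j-1}D'$ satisfy (4.5) with $j+1$ in place of $j$.

With $S,D,B$ from the final step $j=N$, define
$$
J=\mathcal U\iota,\qquad H_{\rm eff}=H_\kappa+E^\sharp+\varepsilon\,\iota^*D\iota,\qquad R=\mathcal U(B+R_1)\mathcal U^* .
$$
Then $R\in\mathcal L^{\rm op}$ by Lemma A.2(ii). Equation (3.6) follows from $(H_\kappa+G+\varepsilon D)\iota=\iota H_{\rm eff}$.

**(d) Conclusion.** For general $\lambda$, the operators $U$ and $G$ are unchanged, while $H_\kappa,V\in\lambda\mathcal L$. The operators $S$, $D$, $B$ and $\operatorname{ad}_S^{N-1}C_S$ arise from these by finitely many linear and bilinear operations on $\mathcal L$. They therefore lie in $\lambda^M\mathcal L$ for some $M(N)$. If $\varepsilon\lambda^M\le1$, then $\varepsilon S\in\mathcal L$. So the conjugations in (c) are controlled uniformly, and $R\in\lambda^M\mathcal L^{\rm op}$.

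By (3.6), $J(t)\mathsf U_{\rm eff}(t)$ is the evolution of $J(0)$ under $H^\sharp-\varepsilon^NR$. Lemma A.2(iii) then gives (3.7).

Property 2 follows from the definition of $H_{\rm eff}$, from
$$
\|J^*AJ-J_0^*AJ_0\|\le\varepsilon\,\|[USU^*,A]\|,
$$
and from Lemma A.2(i) and (ii). Under the hypothesis of property 3, no object in the construction depends on $t$. Under that of property 4, the local terms of $\partial_uH_u$ are scalar for $t\le t_1$, and they are annihilated by $\mathcal I_{H_u}$ because $\int W=0$. On this interval $U=1$, and the coefficients of $V$ vanish. By induction, so do those of $S$. ∎

### Proof of Proposition 3.2

We compute modulo $\varepsilon^3\mathcal L$. Since $N\ge3$, (4.4) and (4.5) give
$$
H_{\rm eff}=\iota^*\Big(\tilde H+\varepsilon C_S-\tfrac{\mathrm i}{2}\varepsilon^2[S,C_S]\Big)\iota .
$$
Recall that $\iota^*S\iota=0$, and that $H_\kappa+G$ and $D$ commute with $\Pi_0$. Hence $\iota^*C_S\iota=\mathrm i\varepsilon\,\iota^*[V,S]\iota$ and $\iota^*[S,D]\iota=0$. Comparing (4.4) with (4.5) also shows that $C_S\in D-V+\varepsilon\mathcal L$. Therefore
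$$
H_{\rm eff}=\iota^*\tilde H\iota+\tfrac{\mathrm i}{2}\varepsilon^2\,\iota^*[V,S]\,\iota .
$$
The first term is $J_0^*H^\sharp J_0-\mathrm i\varepsilon J_0^*\dot J_0$.

By (4.2) and the first induction step, $S\in\sum_\nu(\mathcal I_GA_\nu)v_\nu+\varepsilon\mathcal L$. Here we used that this sum is self-adjoint modulo $\varepsilon\mathcal L$. By (4.1) and $\partial_\mu\Omega=\mathrm iUA_\mu\Omega_0$,
$$
\langle\Omega_0,[A_\mu,\mathcal I_GA_\nu]\Omega_0\rangle=2\mathrm i\,\mathcal M_{\mu\nu}.
$$
Lemma B.1(ii) now yields the claim. For general $\lambda$, the same computation holds modulo $\varepsilon^3\lambda^M\mathcal L$ after enlarging $M$. ∎

### Proof of Theorem 3.1

Apply Theorem 3.5 with $\lambda=1$ and $N=n+d+1$. Only (3.3) remains to be shown. Put $\Phi(t)=J(t)\psi(t)$, so that $\Phi(0)=\Psi(0)$.

**(a) The cutoffs are locally invisible in $\Phi$.** By Lemma C.1, $\psi(t)$ is concentrated at $z(t)$. The same lemma, applied to the flow $u\mapsto\mathrm e^{\mathrm iu\varepsilon S(t)}$, shows that $\mathrm e^{\mathrm i\varepsilon S(t)}\iota\psi(t)$ is concentrated at $z(t)$. Since the $q$-derivatives of $U$ are bounded, so is $\Phi(t)$.

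Let
$$
\Delta_x=\tfrac12p_x^2-\kappa(p_x)+h_x-h_x^\sharp .
$$
By (3.2) and admissibility, the kinetic part of $\Delta_x$ vanishes for $|p_x-P_x(t)|\le1$. It is thus bounded by $C_k|p_x-P_x(t)|^k$ for every $k\ge2$. The remaining part is bounded, and it vanishes unless $|q_y-Q_y(t)|>\delta$ for some $y\in B_{r_0}(x)$. Consequently,
$$
\|\Delta_x\Phi(t)\|\le C_k\,\varepsilon^{k/2}\qquad\text{for all }k\ge2.\tag{4.6}
$$

**(b) Removing the cutoffs.** With $v$ from Theorem A.1(a), let $Y=X_{(vT+1)/\varepsilon}$ and
$$
H'=H^\sharp+\sum_{x\in Y}\Delta_x,\qquad H''=H'-\varepsilon^NR.
$$
We make three comparisons.

First, $H^\varepsilon$ and $H'$ have the same terms supported in $Y$. By Theorem A.1(a), their Heisenberg evolutions of $A$ differ by at most $C\mathrm e^{-1/\varepsilon}|X|\|A\|$.

Second, by Lemma A.2(iii), the Heisenberg evolutions of $A$ under $H'$ and $H''$ differ by at most $C\varepsilon^n|X|^2\|A\|$.

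Third, $\Phi(t)$ is a Schwartz function, and by (3.6) it solves
$$
\mathrm i\varepsilon\dot\Phi=\Big(H''-\sum_{x\in Y}\Delta_x\Big)\Phi .
$$
Let $\mathsf U''$ be the propagator of $H''$. Duhamel's formula, (4.6) and $|Y|\le C|X|\varepsilon^{-d}$ give
$$
\|\mathsf U''(t)\Phi(0)-\Phi(t)\|\le\frac1\varepsilon\int_0^t\sum_{x\in Y}\|\Delta_x\Phi(s)\|\,\mathrm ds\le C_k|X|\,\varepsilon^{k/2-d-1}.
$$
Taking $k=2N$ and adding the three errors proves (3.3). ∎

### Proof of Corollary 3.3

By Theorem 3.1(1) and (2), we may replace $\langle\Psi(t),A\Psi(t)\rangle$ by $\langle\psi(t),J_0^*AJ_0\psi(t)\rangle$ at a cost of $\mathcal O(\varepsilon)$.

(a) Let $\phi=\langle\Omega,F\Omega\rangle$. By Lemma B.2(ii), this is a localised scalar coefficient. Since $\|\partial_x\Omega\|\le C$,
$$
J_0^*F\mathrm e^{\mathrm i\xi\cdot p}J_0=\phi\,\mathrm e^{\mathrm i\xi\cdot p}+\mathcal O(\varepsilon)
$$
in norm. Taylor's formula, (2.2) and the concentration of $\psi(t)$ give
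$$
\begin{aligned}
\bar\phi\,\psi(t)&=\Big(\bar\phi(t,Q)+\sqrt\varepsilon\sum_y\partial_y\bar\phi(t,Q)\,\tilde q_y\Big)\psi(t)+\mathcal O(\varepsilon),\\
\mathrm e^{\mathrm i\xi\cdot p}\psi(t)&=\mathrm e^{\mathrm i\xi\cdot P}\big(1+\mathrm i\sqrt\varepsilon\,\xi\cdot\tilde p\big)\psi(t)+\mathcal O(\varepsilon),
\end{aligned}
$$
with fluctuation operators taken at $z(t)$. Since $\psi$ is centred, Lemma C.2 shows that their expectations in $\psi(t)$ are $\mathcal O(\sqrt\varepsilon)$. Taking the inner product of the two lines proves (a).

(b) Here $J_0^*AJ_0=A$. In the notation of Lemma C.2, Duhamel's formula gives
$$
\big\|(\mathrm e^{\mathrm i\theta\cdot q^{\rm H}(t)}-\mathrm e^{\mathrm i\theta\cdot q^{\rm lin}(t)})\psi\big\|\le\int_0^1\big\|\theta\cdot(q^{\rm H}(t)-q^{\rm lin}(t))\,\mathrm e^{\mathrm iu\theta\cdot q^{\rm lin}(t)}\psi\big\|\,\mathrm du .
$$
The Weyl operator $\mathrm e^{\mathrm iu\theta\cdot q^{\rm lin}(t)}$ shifts each fluctuation operator by a bounded scalar, so it preserves concentration at $z(0)$. By Lemma C.2, the integrand is $\mathcal O(\sqrt\varepsilon)$. ∎

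### Proof of Theorem 3.4

Let $N=n+d+2$, $M=M(N)$ and $\lambda=\varepsilon^{-\beta/M}$. Fix a real smooth periodic $\kappa_1$ that equals $s^2/2$ on $[-1,1]$, and set $\kappa(s)=\lambda\kappa_1(s/\sqrt\lambda)$. Then (3.5) holds and $\varepsilon\lambda^M\le1$. Theorem 3.5 and the proof of Proposition 3.2 give all assertions, with $\alpha=\beta/(2M)$, for the evolution generated by $H^\sharp$. It remains to remove the momentum cutoff.

By Lemma B.1(iii), every $B\in\mathcal L$ satisfies
$$
\|[p_x^k,B]\varphi\|\le C_k\,\varepsilon\sum_{j<k}\|p_x^j\varphi\|.
$$
Apply this first to $B=\varepsilon S$ along the flow $\mathrm e^{\mathrm iu\varepsilon S}$, and then to $B=H_{\rm e}^\sharp$ along the Schrödinger evolution. Both evolutions preserve the Sobolev spaces. Induction on $k$, together with the bounds on the derivatives of $U$, yields $\|p_x^k\Psi(t)\|\le C_k$ on $I$. Hence $\Delta_x=p_x^2/2-\kappa(p_x)$ satisfies
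$$
\|\Delta_x\Psi(t)\|\le C_k\lambda^{1-k/2}\qquad\text{for all }k\ge2.
$$

Take $Y$ as above and let $H'=H^\varepsilon-\sum_{x\in Y}\Delta_x$. By Duhamel's formula, evolving $\Psi(0)$ with $H'$ instead of $H^\varepsilon$ changes the vector by at most $C_k|X|\varepsilon^{-d-1}\lambda^{1-k/2}$. This is $\mathcal O(|X|\varepsilon^n)$ for large $k$. Finally, $H'$ and $H^\sharp$ have the same terms supported in $Y$. Theorem A.1(a) and (3.7) complete the proof. ∎

## Appendix A. Lieb–Robinson bounds

For a Hamiltonian given as a sum of local terms, let $\tau_{t,s}$ be its Heisenberg evolution. Let $\tau^Y_{t,s}$ be the evolution generated by those terms that are supported in $Y$.

**Theorem A.1** (Restriction of the dynamics). *Let $A\in\mathcal B_X$.*

*(a) Let $H(t)=\sum_xk_x+\sum_xb_x(t)$. Assume that $k_x$ is a time-independent, possibly unbounded self-adjoint operator acting on the nuclear factor at $x$, and that the $b_x(t)\in\mathcal B_{B_{r_0}(x)}$ are self-adjoint, norm-continuous and uniformly bounded. Then the evolution generated by $H(t)/\varepsilon$ satisfies*
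$$
\|\tau_{t,s}(A)-\tau_{t,s}^{X_r}(A)\|\le C|X|\|A\|\,\mathrm e^{v|t-s|/\varepsilon-r},
$$
*with $C$ and $v$ independent of the $k_x$.*

*(b) Let $K(u)=\sum_{x,r}K^r_x(u)$, $u\in[0,1]$, with self-adjoint norm-continuous terms $K_x^r(u)\in\mathcal B_{B_r(x)}$ obeying $\|K_x^r(u)\|\le C_m(1+r)^{-m}$ for all $m$. Then its evolution satisfies, for all $m$,*
$$
\|\tau_{u,u'}(A)-\tau^{X_r}_{u,u'}(A)\|\le C'_m|X|\|A\|(1+r)^{-m}.
$$

This is [NSY1, Theorem 3.4(ii)] for exponential and polynomial decay functions; see [NSY2] for even fermionic interactions. The on-site terms are removed there by passing to the interaction picture. The proof then uses only that algebras of disjoint sets commute, so it applies to the $\mathcal B_X$.

**Lemma A.2.** *Let $A\in\mathcal B_X$.*

*(i) Every $B\in\mathcal L^{\rm op}$ satisfies $\|[B,A]\|\le C|X|\|A\|$.*

*(ii) The evolutions in Theorem A.1(b) preserve localisation at $x$.*

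*(iii) Let $H$ be as in Theorem A.1(a), let $\eta\in\mathbb R$, and let $R(t)\in\mathcal L^{\rm op}$ be self-adjoint and norm-continuous. For times in $I$, the evolutions of $A$ generated by $H/\varepsilon$ and by $(H-\eta R)/\varepsilon$ differ by at most $C|\eta|\,\varepsilon^{-d-1}|X|^2\|A\|$.*

*Proof.* (i) Sum the bound $\|[B_x,A]\|\le C_m\|A\|(1+\operatorname{dist}(x,X))^{-m}$ over $x$.

(ii) Approximate the operator in $\mathcal B_{B_r(x)}$ and evolve the approximant with the dynamics restricted to $(B_r(x))_r\subset B_{2r}(x)$. Both errors decay faster than any power of $r$.

(iii) By Duhamel's formula, the difference is at most $|\eta|T\varepsilon^{-1}\sup_{s,t}\|[R(s),\tau_{t,s}(A)]\|$. With $r_1=\lceil vT/\varepsilon\rceil$, write
$$
\tau_{t,s}(A)=\tau_{t,s}^{X_{r_1}}(A)+\sum_{r\ge r_1}\big(\tau_{t,s}^{X_{r+1}}-\tau_{t,s}^{X_r}\big)(A).
$$
The $r$-th summand lies in $\mathcal B_{X_{r+1}}$ and has norm at most $C|X|\|A\|\mathrm e^{r_1-r}$. Apply (i) to each term and use $|X_r|\le c_0|X|(1+r)^d$. ∎

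## Appendix B. Operations preserving locality

**Lemma B.1** (Semiclassical calculus).

*(i) $\mathcal S_x$ is closed under sums, products, adjoints and $\partial_t$. Moreover $[\mathcal L,\mathcal S_x]\subset\mathcal S_x$, and hence $[\mathcal L,\mathcal L]\subset\mathcal L$.*

*(ii) If $B=\sum f\mathrm e^{\mathrm i\xi\cdot p}\in\mathcal L$ and $O=\sum f'\mathrm e^{\mathrm i\xi'\cdot p}\in\mathcal S_x$, then*
$$
[B,O]-\sum[f,f']\,\mathrm e^{\mathrm i(\xi+\xi')\cdot p}\in\varepsilon\mathcal S_x .
$$

*(iii) If $B\in\mathcal L$, then $[q_y,B]$ and $[p_y,B]$ belong to $\varepsilon\mathcal S_y$. In particular, if $B$ is a sum of localised coefficients, then $\partial_yB$ is a coefficient localised at $y$.*

*Proof.* The operator $\mathrm e^{\mathrm i\xi\cdot p}$ translates by $\varepsilon\xi$. Hence
$$
f\mathrm e^{\mathrm i\xi\cdot p}\,f'\mathrm e^{\mathrm i\xi'\cdot p}=f\,f'(\cdot+\varepsilon\xi)\,\mathrm e^{\mathrm i(\xi+\xi')\cdot p},\qquad(f\mathrm e^{\mathrm i\xi\cdot p})^*=f^*(\cdot-\varepsilon\xi)\,\mathrm e^{-\mathrm i\xi\cdot p}.\tag{B.1}
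$$
Translations preserve $\|\cdot\|_m$, and
$$
\|ff'\|_m\le2^m\|f\|_m\|f'\|_m,\qquad\|f(\cdot+\varepsilon\xi)-f\|_m\le\varepsilon|\xi|_1\|f\|_{m+1}.\tag{B.2}
$$
Neither bound depends on the number of variables. This proves the first sentence of (i).

Now consider a term of $O$ supported in $B_r(x)$ and a term of $B$ supported in $B_{r'}(y)$. These terms commute, and so do their coefficients, unless $\operatorname{dist}(x,y)\le r+r'$. There are at most $c_0(1+r+r')^d$ such sites $y$, and the commutator is supported in $B_{r+2r'}(x)$. The polynomial factors are absorbed by the weights in (2.1). Thus (B.1) and (B.2) give the rest of (i), and also (ii).

For (iii), use $[q_y,\mathrm e^{\mathrm i\xi\cdot p}]=-\varepsilon\xi_y\mathrm e^{\mathrm i\xi\cdot p}$ and $[p_y,f]=-\mathrm i\varepsilon\partial_yf$. Only terms whose ball $B_r(x)$ contains $y$ contribute. For each $r$ there are at most $c_0(1+r)^d$ such centres $x$, and their balls lie in $B_{2r}(y)$. ∎

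**Lemma B.2** (Evolution of coefficients). *Let $f$ be a coefficient localised at $x$. Then so are the following.*

*(i) The integral $\int\phi(s)\,\mathrm e^{\mathrm isH}f\mathrm e^{-\mathrm isH}\mathrm ds$, where $H$ satisfies (A1) and $\int(1+|s|)^m|\phi(s)|\mathrm ds<\infty$ for all $m$.*

*(ii) The conjugates $U_u^*fU_u$ and $U_ufU_u^*$, $u\in[0,1]$. Here $\partial_uU_u=\mathrm iK_uU_u$, $U_0=1$, and $K_u$ is a sum of self-adjoint coefficients that are uniformly localised and continuous in $u$.*

*(iii) For self-adjoint $f$, the solution of $\partial_\sigma Y=\mathrm iYf(t,q+\sigma e_x)$ with $Y(0)=1$.*

*In (i) and (ii), each seminorm of the result is bounded by a constant times a seminorm of $f$. In (iii), each seminorm grows at most polynomially in $|\sigma|$.*

*Proof.* We use the Landau–Kolmogorov inequality
$$
\|F\|_k\le C_k\,\|F\|_0^{1/2}\,\|F\|_{2k}^{1/2}.\tag{B.3}
$$
Its constant does not depend on $\Lambda$. Indeed, a derivative of order at most $k$ involves at most $k$ of the variables $q_y$. So it suffices to apply the scalar inequality on $I\times\mathbb R^k$ to matrix elements of $F$, with the other variables frozen.

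Let $F$ denote the result in (i) or (ii). Define $F_r$ by replacing $f$ with $\sum_{r'\le r}f^{r'}$ and restricting the generator to $(B_r(x))_r$. Then $F_r$ is a coefficient supported in $B_{2r}(x)$. By Theorem A.1,
$$
\|F-F_r\|_0\le C_m(1+r)^{-m}\quad\text{for all }m.
$$
In case (i), this follows from part (a) with $\varepsilon=1$ for $|s|\le r/(2v)$, and from the decay of $\phi$ for larger $|s|$.

The restricted generator has $\|\cdot\|_k$-norm at most $C_k(1+r)^d$. By Duhamel's formula and unitarity, the derivatives of order $k$ of its propagator at time $s$ are bounded by $C_k(1+|s|)^k(1+r)^{dk}$. Therefore $\|F_r\|_k\le C_k(1+r)^{dk}$, and (B.3) gives
$$
\|F_{r+1}-F_r\|_k\le C_{k,m}(1+r)^{dk-m/2}\quad\text{for all }k,m.
$$
Hence $F=F_0+\sum_r(F_{r+1}-F_r)$ is a representation of the form (2.1). Every constant above is proportional to a seminorm of $f$.

In (iii), let $Y_r$ solve the equation with the self-adjoint part of $\sum_{r'\le r}f^{r'}$ in place of $f$. Then $Y_r$ is unitary and supported in $B_r(x)$, and
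$$
\|Y-Y_r\|_0\le C_m|\sigma|(1+r)^{-m},\qquad\|Y_r\|_k\le C_k(1+|\sigma|)^k .
$$
We conclude with (B.3) as before. ∎

These representations are continuous in $u$ and $\sigma$, so they can be integrated over these parameters. For self-adjoint operators we always symmetrise the individual terms.

## Appendix C. Propagation of concentration

Here $\lambda=1$, and the cutoffs satisfy (3.2). By step (a) in the proof of Theorem 3.5 and Lemma B.1(iii), $\partial_xE^\sharp$ is a coefficient localised at $x$. It therefore obeys (2.2).

**Lemma C.1** (Moments). *Let $\mathrm i\varepsilon\dot\varphi=(H_0+\varepsilon B)\varphi$ on a time interval of bounded length, with $B\in\mathcal L$ self-adjoint. Assume either that $H_0=H_\kappa+E^\sharp$ and $z(t)$ is admissible, or that $H_0=0$ and $z$ is constant. Then, for Schwartz initial data,*
$$
M_k(\varphi(t),z(t))\le C_k\,M_k(\varphi(0),z(0)).
$$

*Proof.* For fixed $\Lambda$ and $\varepsilon$, the generator and its iterated commutators with $q$ and $p$ are bounded. The evolution therefore preserves Schwartz space, which justifies the computations below.

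For a fluctuation operator $Z$ at $z(t)$ put $Z'=\partial_tZ+\frac{\mathrm i}{\varepsilon}[H_0+\varepsilon B,Z]$. In the first case, (3.1), (3.2) and Lemma B.1(iii) give
$$
\begin{aligned}
\tilde q_x'&\in\varepsilon^{-1/2}\big(\kappa'(p_x)-\kappa'(P_x)\big)+\varepsilon^{1/2}\mathcal S_x,\\
\tilde p_x'&\in-\varepsilon^{-1/2}\big(\partial_xE^\sharp(t,q)-\partial_xE^\sharp(t,Q)\big)+\varepsilon^{1/2}\mathcal S_x .
\end{aligned}\tag{C.1}
$$
In the second case only the terms in $\varepsilon^{1/2}\mathcal S_x$ are present.

Two bounds follow. By the mean value theorem and (2.2), $\|Z'\zeta\|\le CM_1(\zeta,z(t))$ for all Schwartz vectors $\zeta$. Moreover, $Z'\in\varepsilon^{-1/2}\mathcal S_x$, and by Lemma B.1(iii) each commutator with a fluctuation operator gains a factor $\varepsilon^{1/2}$. So all iterated commutators of $Z'$ with at least one fluctuation operator are uniformly bounded.

Duhamel's formula gives
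$$
\|Z_1\cdots Z_k\varphi(t)\|\le M_k(\varphi(0),z(0))+\sum_{j=1}^k\int_0^t\|Z_1\cdots Z_j'\cdots Z_k\varphi(s)\|\,\mathrm ds .
$$
After commuting $Z_j'$ to the left, the two bounds show that the integrand is at most $C_kM_k(\varphi(s),z(s))$. Take the maximum over all monomials of degree at most $k$ and apply Grönwall's inequality. ∎

**Lemma C.2** (Linearisation). *Let $z$ be admissible. Define $q_x^{\rm H}(t)=\mathsf U_{\rm eff}(t)^*\tilde q_x\mathsf U_{\rm eff}(t)$, with $\tilde q_x$ taken at $z(t)$, and define $p_x^{\rm H}(t)$ likewise. Let $p^{\rm lin}=\dot q^{\rm lin}$.*

*Then $q_x^{\rm lin}(t)$ and $p_x^{\rm lin}(t)$ are real linear combinations of the fluctuation operators at $z(0)$, with coefficients bounded in $\ell^1$. For all Schwartz vectors $\varphi$,*
$$
\|(q_x^{\rm H}(t)-q_x^{\rm lin}(t))\varphi\|+\|(p_x^{\rm H}(t)-p_x^{\rm lin}(t))\varphi\|\le C\sqrt\varepsilon\,M_2(\varphi,z(0)).
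$$

*Proof.* Near $Q(t)$ we have $E=E^\sharp$. By (2.2), the Hessian in (3.4) is uniformly bounded as an operator on $\ell^\infty(\Lambda)$. The same is then true for the propagator of (3.4), which is the first assertion.

Next expand (C.1) to second order, using $\kappa''(P_x)=1$ and (2.2). For all Schwartz vectors $\zeta$ we obtain
$$
\|(\tilde q_x'-\tilde p_x)\zeta\|+\Big\|\Big(\tilde p_x'+\sum_y\partial_x\partial_yE(t,Q)\,\tilde q_y\Big)\zeta\Big\|\le C\sqrt\varepsilon\,M_2(\zeta,z(t)).
$$
Take $\zeta=\mathsf U_{\rm eff}(t)\varphi$ and apply Lemma C.1. The vectors $q_x^{\rm H}(t)\varphi$ and $p_x^{\rm H}(t)\varphi$ then solve the first-order form of (3.4) up to an inhomogeneity of size $C\sqrt\varepsilon\,M_2(\varphi,z(0))$, uniformly in $x$. Grönwall's inequality for the maximum over $x$ finishes the proof. ∎
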